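# An explicit Jordan constant for the Cremona group in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite group of birational automorphisms of an $n$-dimensional rationally connected variety in characteristic zero has a normal abelian subgroup of index at most $\exp(2\cdot10^7\,n^3(\log_2 2n)^2)$. A leading-term argument similar to one of Kraft and Schwarz reduces the main estimate to Fano varieties. There we replace boundedness of Fano varieties by a quantitative theorem on isometry groups of spaces with nonnegative Ricci curvature.

## 1. Introduction

Let $J(n)$ be the least number such that every finite subgroup of $\operatorname{Bir}(X)$, for every rationally connected $n$-fold $X$ in characteristic zero, has a normal abelian subgroup of index at most $J(n)$. In particular, $J(n)$ bounds the Jordan constant of the Cremona group $\operatorname{Bir}(\mathbb P^n)$.

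**Previous results.**

- Serre [Se] proved that the plane Cremona group is Jordan and asked about higher dimensions. Yasinsky [Y] found the exact constant $7200$ for the complex plane.
- Prokhorov and Shramov [PS2] proved $J(3)\le 10368^2$.
- In general $J(n)<\infty$, by Prokhorov–Shramov [PS1] and Birkar's boundedness theorem [B]. That proof supplies no explicit value, and Moraga's 2026 survey [M, §8] records that explicit bounds are not known, even for Fano varieties.
- For $p$-groups there are explicit results in every dimension, due to J. Xu [X], Kollár–Zhuang [KZ] and Haution [H]. They do not control mixed groups such as $\mathbb Z/p\rtimes\mathbb Z/b$.

To my knowledge, the following is the first explicit bound for any $n\ge4$.

**Theorem A.** For every $n\ge1$,
$$J(n)\le \exp\big(2\cdot 10^7\,n^3(\log_2 2n)^2\big).$$

Symmetric groups give $J(n)\ge (n+1)!$ for $n\ge4$. Thus $\log J(n)$ lies between constant multiples of $n\log n$ and $n^3\log^2n$. We do not claim that the exponent $3$ is sharp.

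**Theorem B.** Let $p$ be a prime, and let $\mathbb Z/b$, $b\ge2$, act faithfully on $\mathbb Z/p$. If $\mathbb Z/p\rtimes\mathbb Z/b$ acts faithfully on a rationally connected $n$-fold, then $b+1\le 9^n$.

The image of a faithful covariant is unirational. So the bound in Theorem A holds for every finite group of essential or covariant dimension at most $n$. Applying Theorem B to a Borel subgroup gives, for primes $p\ge5$,
$$\operatorname{covdim}\mathrm{PSL}_2(\mathbb F_p)\ \ge\ \operatorname{ed}_{\mathbb C}\mathrm{PSL}_2(\mathbb F_p)\ \ge\ \log_9\frac{p+1}{2}.$$
Reichstein's method [R] shows that these dimensions tend to infinity, but gives no rate.

**Method.** Kraft and Schwarz [KS, §4 and Proposition 10.1] replace a covariant by its leading term. This produces a cone with a faithful action. Projectivizing the cone lowers the dimension by one and loses only central elements. In §4 we apply a similar argument to normal cones. It reduces our main estimate to Fano varieties whose dimensions add up to at most $n$.

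The Fano case rests on a metric theorem. Call a compact $\mathrm{RCD}(0,N)$ space $(X,d,\mathfrak m)$, with $N\ge2$ and $\mathfrak m(X)=1$, an *admissible $\Gamma$-space* if:

- the finite group $\Gamma$ acts by measure-preserving isometries;
- some connected $\Gamma$-invariant open set $X^\circ$ of full measure is locally isometric to a smooth Riemannian $N$-manifold, with $\mathfrak m$ proportional to its volume.

Closed manifolds with $\mathrm{Ric}\ge0$ are examples.

An automorphism $h$ of a finite abelian group $A$ is *coprime* if, for every prime $p$, its order on the Sylow $p$-subgroup is prime to $p$. Write $o(h,A)$ for its order. A coprime automorphism acting trivially on all factors of an invariant filtration is trivial.

**Theorem C.** Let $\Gamma=A\rtimes\langle h\rangle$ be finite, with $A$ abelian and $h$ coprime on $A$. If $A$ acts faithfully on an admissible $\Gamma$-space of dimension $N$, then
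$$\log o(h,A)\le 30000\,N^2(\log_2N)^2 .$$

This is related to the Margulis lemma of Kapovitch and Wilking [KW], whose constants come from compactness arguments.

We do not use [B]. We do use the classification of finite simple groups and two 2026 preprints, [GSS] and [H]. The results needed from them are stated below.

## 2. Displacement functions

In §§2–3 we work under the hypotheses of Theorem C. Unmarked integrals are taken with respect to $\mathfrak m$.

### Standard facts

We use the following properties of compact $\mathrm{RCD}(0,N)$ spaces.

**(R1)** The heat semigroup $P_t=e^{t\Delta}$ has a positive, symmetric, Lipschitz kernel $p_t$ [JLZ]. The kernel is $\Gamma$-invariant and is smooth on $X^\circ$. If $F,G$ are bounded solutions of the heat equation, $G>0$, and $\varphi$ is smooth, then integration by parts gives
$$\frac d{dt}\int\varphi(F/G)\,G=-\int\varphi''(F/G)\,|\nabla(F/G)|^2\,G.\tag{1}$$

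**(R2)** The local Poincaré inequality and its reverse hold [AGS]:
$$2t|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le 2tP_t|\nabla f|^2 .$$

**(R3)** Every function $v=\inf_y\big(\tfrac12d(\cdot,y)^2+\psi(y)\big)$, in particular $\frac12 d(\cdot,z)^2$, satisfies $\Delta v\le N$ as a measure [G]. Consequently $\int d(x,y)^2p_t(x,y)\,d\mathfrak m(y)\le2Nt$.

**(R4)** For each $z$ and almost every $y$ there is a unique geodesic $\gamma\colon[0,1]\to X$ from $z$ to $y$. The map $y\mapsto\gamma(s)$ pushes $\mathfrak m$ forward to a measure at most $s^{-N}\mathfrak m$ [GRS].

**(R5)** Let $v_-\le v_+$ be Lipschitz, with $\Delta v_-\ge-M$ and $\Delta v_+\le M$. Then some $u\in D(\Delta)$ satisfies $v_-\le u\le v_+$ and $|\Delta u|\le M$. This is the Lewy–Stampacchia inequality [GM].

**(R6)** The quotient $X/A$ is $\mathrm{RCD}(0,N)$, and its Sobolev calculus is that of the $A$-invariant functions on $X$ [GKMS].

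### Overlaps

We always relate time $t$ to a logarithmic scale $\tau$ by $t=e^{2\tau}/4$. For $a\in A$ put
$$\lambda_a(x)=\log d(x,ax),\qquad f_a^\tau(x)=\int\sqrt{p_t(x,y)\,p_t(x,ay)}\,d\mathfrak m(y).$$
Both functions are $A$-invariant, because $A$ is abelian. For $a\ne1$ the fixed set of $a$ is null, so $\lambda_a$ is finite almost everywhere.

By duality, the left inequality in (R2) says that for $x\in X^\circ$ and $v\in T_xX^\circ$,
$$\int\big(\partial_v\log p_t(x,y)\big)^2p_t(x,y)\,d\mathfrak m(y)\le\frac{|v|^2}{2t}.\tag{2}$$
Hence $x\mapsto\sqrt{p_t(x,\cdot)}\in L^2$ is $(8t)^{-1/2}$-Lipschitz. This gives the first of the bounds
$$1-\tfrac14e^{2(\lambda_a-\tau)}\le f_a^\tau\le\sqrt{8N}\,e^{\tau-\lambda_a}.\tag{3}$$
For the second, note that every $y$ lies at distance at least $d(x,ax)/2$ from one of $x$ and $a^{-1}x$. Apply Cauchy–Schwarz and (R3) on the two resulting regions.

Set
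$$\beta=\tfrac12\log(128N),\qquad w=129\beta,\qquad \Lambda=\big(N\log_2(400N^2)+5\big)w .$$
By (3),
$$\lambda_a\le\tau\ \Rightarrow\ f_a^\tau\ge\tfrac34,\qquad\qquad \lambda_a\ge\tau+\beta\ \Rightarrow\ f_a^\tau\le\tfrac14.\tag{4}$$

The next lemma is a commutator estimate in the spirit of Ambrosio–Trevisan [AT]. Its constant depends on neither $\tau$ nor $N$.

**Lemma 1.** If $u\in D(\Delta)$ is $A$-invariant, then $r=\max_{a\in A}|\langle\nabla u,\nabla f_a^\tau\rangle|$ satisfies $\|r\|_2\le4\|\Delta u\|_2$.

*Proof.* Let $\pi_t=p_t\cdot\mathfrak m\otimes\mathfrak m$, a symmetric probability measure on $X\times X$. Put
$$\ell(x,y)=\langle\nabla u(x),\nabla_x\log p_t(x,y)\rangle,\qquad Q(x,y)=\ell(x,y)-\frac{u(y)-P_tu(x)}{2t}.$$
Expanding the square and using (2) and (R2) gives
$$\int Q(x,y)^2p_t(x,y)\,d\mathfrak m(y)\le\frac{|\nabla u|^2-2\langle\nabla u,\nabla P_tu\rangle+P_t|\nabla u|^2}{2t}(x).$$
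Integrating in $x$ and using $\|u-P_tu\|_2\le t\|\Delta u\|_2$, we get
$$\|Q\|^2_{L^2(\pi_t)}\le\frac1t\int\langle\nabla u,\nabla(u-P_tu)\rangle\le\|\Delta u\|_2^2 .$$
Now let $R(x,y)=\ell(x,y)+\ell(y,x)+\Delta u(y)$. Then
$$R(x,y)=Q(x,y)+Q(y,x)+\frac{(u-P_tu)(x)+(u-P_tu)(y)}{2t}+\Delta u(y),$$
so $\|R\|_{L^2(\pi_t)}\le4\|\Delta u\|_2$.

Fix $x$ and put $g(y)=\sqrt{p_t(x,y)p_t(x,ay)}$. Differentiate $f_a^\tau$ under the integral sign, and add the identity $\int(\langle\nabla u,\nabla g\rangle+g\Delta u)=0$. Since $u$ is invariant, the result is
$$\langle\nabla u,\nabla f_a^\tau\rangle(x)=\tfrac12\int g(y)\big(R(x,y)+R(x,ay)\big)\,d\mathfrak m(y).$$
By Cauchy–Schwarz, $r(x)^2\le\int R(x,y)^2p_t(x,y)\,d\mathfrak m(y)$. Integrate in $x$. ∎

For a nonempty set $S\subset A\setminus\{1\}$, let $\lambda_S=\min_{a\in S}\lambda_a$, and let $\mu_S$ be its smallest median. Write $\mu_a$ for $\mu_{\{a\}}$.

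**Lemma 2.** For each integer $k\ge1$, the sets $\{\lambda_S\le\mu_S-kw\}$ and $\{\lambda_S\ge\mu_S+kw\}$ each have measure at most $2^{-k-1}$.

*Proof.* Fix $\alpha\in\mathbb R$. Let $m_-,m_0,m_+$ be the measures of the sets where $\lambda_S\le\alpha$, $\ \alpha<\lambda_S<\alpha+w$, and $\lambda_S\ge\alpha+w$, respectively.

Let $\theta$ equal $0$ below $\frac14$, equal $1$ above $\frac34$, and be affine in between. With $W=128\beta$, put
$$g_\tau=\theta\big(\max_{a\in S}f_a^\tau\big),\qquad\Psi=\int_\alpha^{\alpha+W}g_\tau\,d\tau .$$
By (4), $\Psi=W$ on the first set and $\Psi=0$ on the third. So $\operatorname{Var}\Psi\ge W^2m_-m_+$. Also by (4), $\nabla g_\tau$ vanishes almost everywhere outside $\{\tau<\lambda_S<\tau+\beta\}$.

Solve $-\Delta u=\Psi-\int\Psi$. The solution is $A$-invariant, and $\|\Delta u\|_2^2=\operatorname{Var}\Psi$. By Lemma 1 and Cauchy–Schwarz,
$$\operatorname{Var}\Psi=\int\langle\nabla u,\nabla\Psi\rangle\le8\|\Delta u\|_2\int_\alpha^{\alpha+W}\mathfrak m(\tau<\lambda_S<\tau+\beta)^{1/2}d\tau\le8\|\Delta u\|_2\sqrt{W\beta m_0}.$$
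Hence $\operatorname{Var}\Psi\le W^2m_0/2$, and so $m_-m_+\le m_0/2$.

If $\alpha+w\le\mu_S$, then $m_+\ge\frac12$, and therefore $m_-\le\frac12(m_-+m_0)$. Iterating with $\alpha=\mu_S-w,\ \mu_S-2w,\dots$ gives the lower tail. The upper tail is symmetric. ∎

The element attaining the minimum $\lambda_S(x)$ depends on $x$. We now show that a single element does almost as well, with a loss independent of $|S|$. The idea of comparing points in the interior of a geodesic comes from Colding–Naber [CN].

**Lemma 3.** Some $a\in S$ satisfies $\mu_a\le\mu_S+\Lambda$.

*Proof.* We work on $Y=X/A$, using (R6). Put
$$s=1-\frac1{4N},\qquad\delta=\frac1{400N^2},\qquad s'=(1-\delta)s,\qquad\tau=\mu_S+2w.$$
Choose $z,y\in Y$ independently with law $\mathfrak m$. Let $\gamma$ be the geodesic from $z$ to $y$, and put $x=\gamma(s)$ and $x'=\gamma(s')$.

By (R4), for fixed $z$ and $\sigma\in[s',s]$, the law of $\gamma(\sigma)$ is at most $2\mathfrak m$. So the law of $(z,x)$ is at most $2\,\mathfrak m\otimes\mathfrak m$. The point $x'$ lies at fraction $\delta$ along the geodesic from $x$ to $z$. A second use of (R4) gives
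$$\operatorname{Law}(x,x')\le2\delta^{-N}\,\mathfrak m\otimes\mathfrak m.\tag{5}$$

For fixed $z$, consider
$$v_+=\frac{d(z,\cdot)^2}{2s},\qquad v_-=\sup_{y'}\Big(\frac{d(z,y')^2}2-\frac{d(\cdot,y')^2}{2(1-s)}\Big).$$
The triangle inequality gives $v_-\le v_+$. Equality holds at every point lying at fraction $s$ along some geodesic from $z$, and hence at all $\gamma(\sigma)$ with $\sigma\le s$.

By (R3) and (R5), there is $u$ between $v_-$ and $v_+$ with $|\Delta u|\le4N^2$. The function $r$ of Lemma 1 then satisfies $\|r\|_1\le16N^2$.

We have $\nabla u=\nabla v_+$ almost everywhere on $\{v_-=v_+\}$. For almost every $(y,\sigma)$ with $\sigma\in[s',s]$, the point $\gamma(\sigma)$ is a smooth point of $Y$ at which $v_+$ and all $f_a^\tau$ are differentiable. There $\gamma'(\sigma)=(s/\sigma)\nabla u$, and $s/\sigma\le\frac43$. Therefore
$$\mathbb E\max_a|f_a^\tau(x)-f_a^\tau(x')|\le\delta\cdot\tfrac43\cdot2\cdot16N^2<\tfrac18 .$$
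So this maximum is less than $\frac12$ with probability at least $\frac34$. By Lemma 2, we also have $\lambda_S(x)\le\tau$ with probability at least $\frac34$.

Let $a(x)\in S$ attain $\lambda_S(x)$, breaking ties by a fixed ordering. When both events occur, (4) gives $f^\tau_{a(x)}(x')>\frac14$, and hence $\lambda_{a(x)}(x')<\tau+\beta$. By (5) and Fubini, some $a\in S$ satisfies
$$\mathfrak m(\lambda_a<\tau+\beta)\ge\delta^N/4 .$$
Apply Lemma 2 to $\{a\}$ with $k=\lfloor N\log_2(1/\delta)\rfloor+2$. Since $2^{-k-1}<\delta^N/4$, we obtain $\mu_a<\tau+\beta+kw\le\mu_S+\Lambda$. ∎

## 3. Proof of Theorem C

Write $\mathbb E_\tau$ for expectation under $\pi_t$. For a subgroup $K\le A$ put
$$p^K_t(x,y)=\sum_{k\in K}p_t(x,ky),\qquad H_K(\tau)=-\mathbb E_\tau\log p_t^K,\qquad D_K=\frac{dH_K}{d\tau}.$$
One may think of $D_K(\tau)$ as the dimension of $X/K$ at scale $e^\tau$. The next lemma is a monotonicity property of the Fisher metric of the heat kernel; compare [CK, Ge].

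**Lemma 4.** The function $D_K$ is nonincreasing and takes values in $[0,N]$.

*Proof.* Let $q_t=p_t^K/|K|$. This kernel is symmetric, and $q_t(x,\cdot)$ and $p_t(x,\cdot)$ give the same integrals to $K$-invariant functions. By (1) and symmetry,
$$D_K=2t\iint\frac{|\nabla_yq_t|^2}{q_t}=2t\iint\frac{|\nabla_xq_t|^2}{q_t}.$$

Fix $x\in X^\circ$ and a unit vector $v$ at $x$. The function $\partial_vq_t(x,\cdot)$ solves the heat equation. The ratio $\phi=\partial_vq_t/q_t$ is $K$-invariant and has mean zero for $q_t$. Put $I(t)=\int\phi^2q_t$. By (1) and (R2),
$$I'(t)=-2\int|\nabla\phi|^2q_t\le-I(t)/t.$$
So $2tI(t)$ is nonincreasing. By (2) and Cauchy–Schwarz it is at most $1$. Sum over an orthonormal basis and integrate in $x$. ∎

We construct $h$-invariant subgroups $1=K_0<K_1<\dots<K_l=A$. Given $K_{j-1}\ne A$, let $S_j=A\setminus K_{j-1}$ and $\mu_j=\mu_{S_j}$. Choose $a_j\in S_j$ by Lemma 3. Let $K_j$ be generated by $K_{j-1}$ and the $\langle h\rangle$-orbit of $a_j$.

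Let $b_j$ be the size of the orbit of $a_j$ in $A/K_{j-1}$. Then $h^{b_j}$ acts trivially on $K_j/K_{j-1}$. By coprimality,
$$o(h,A)\ \text{ divides }\ \operatorname{lcm}(b_1,\dots,b_l).\tag{6}$$

Put $e_j=H_{K_{j-1}}-H_{K_j}$ and $\varepsilon_j=e_j(\mu_j+2\Lambda)-e_j(\mu_j-\Lambda)$.

**Step 1: $\sum_j\varepsilon_j\le3N\Lambda$.**

The sets $S_j$ decrease, so $\mu_1\le\dots\le\mu_l$. By Lemma 4, $D_{K_j}(\mu_{j+1}+\sigma)\le D_{K_j}(\mu_j+\sigma)$ for every $\sigma$. Hence, by telescoping,
$$\sum_j\big(D_{K_{j-1}}(\mu_j+\sigma)-D_{K_j}(\mu_j+\sigma)\big)\le D_{K_0}(\mu_1+\sigma)\le N.$$
Integrate over $\sigma\in[-\Lambda,2\Lambda]$.

**Step 2: $\varepsilon_j\ge0$, and $\varepsilon_j\ge\frac12\log b_j$ if $b_j\ge30$.**

Write $K=K_{j-1}$, $K'=K_j$, $b=b_j$, $\tau_-=\mu_j-\Lambda$ and $\tau_+=\mu_j+2\Lambda$. Put $q=p_t^K/|K|$ and $\nu=p_t^K/p_t^{K'}\in(0,1]$. Then $e_j=-\mathbb E_\tau\log\nu$.

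By (1), $\mathbb E_\tau[\varphi(\nu)/\nu]$ is nonincreasing for convex $\varphi$. Taking $\varphi(z)=z\log z$ gives $\varepsilon_j\ge0$. The function $z\log z-z\log(1+bz)$ is also convex, since its second derivative is $1/(z(1+bz)^2)$. It gives
$$\varepsilon_j\ge\mathbb E_{\tau_-}\log(1+b\nu)-\mathbb E_{\tau_+}\log(1+b\nu).\tag{7}$$
We estimate both terms using Lemma 2 with $k=10$, noting that $\Lambda\ge11w$.

*At $\tau_-$.* Outside a set of measure $2^{-11}$ we have $\lambda_{S_j}(x)\ge\tau_-+w$. For such $x$, let $U$ be the union of the $K$-translates of the open ball about $x$ of radius $\frac12e^{\lambda_{S_j}(x)}$. By (R3),
$$\int_Uq\ge1-2Ne^{-2w}\ge1-10^{-4}.$$
The translates of $U$ by $K'/K$ are disjoint, so $\int_Uq/\nu\le1$. By Cauchy–Schwarz, $\int q\nu\ge(1-10^{-4})^2$. Hence $\mathbb E_{\tau_-}\nu\ge0.99$. Since $\log(1+b\nu)\ge\nu\log(1+b)$,
$$\mathbb E_{\tau_-}\log(1+b\nu)\ge0.99\log(1+b).$$

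*At $\tau_+$.* Let $c_1,\dots,c_b$ be conjugates of $a_j$ lying in distinct cosets of $K$. As $h$ is a measure-preserving isometry, $\mu_{c_i}=\mu_{a_j}\le\mu_j+\Lambda$. By Lemma 2 and (3), $\int(1-f_{c_i}^{\tau_+})\le10^{-3}$. Put
$$Z(x,y)=\frac1b\sum_i\sqrt{\frac{q(x,c_iy)}{q(x,y)}}.$$
Cauchy–Schwarz gives both $1/\nu\ge bZ^2$ and $\int\sqrt{q(x,y)q(x,c_iy)}\,d\mathfrak m(y)\ge f_{c_i}^{\tau_+}(x)$. The latter implies $\mathbb E_{\tau_+}(Z-1)^2\le2\cdot10^{-3}$. So with probability at least $0.99$ we have $Z\ge\frac12$, and then $b\nu\le4$. Thus
$$\mathbb E_{\tau_+}\log(1+b\nu)\le\log5+0.01\log(1+b).$$

Now (7) gives $\varepsilon_j\ge0.98\log(1+b)-\log5$. This is at least $\frac12\log b$ when $b\ge30$.

**Conclusion.** By (6) and the two steps,
$$\log o(h,A)\le\log 29!+\sum_{b_j\ge30}\log b_j\le72+6N\Lambda .$$
For $N\ge2$ we have $w\le358\log_2N$ and $\Lambda\le4800N(\log_2N)^2$. Theorem C follows. ∎

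## 4. Leading terms and the reduction to Fano varieties

By the Lefschetz principle we work over $\mathbb C$. Varieties are irreducible, and a point counts as rationally connected (RC).

We use the following standard facts; see [PS1].

- A birational action of a finite group $\Gamma$ on an RC variety is regular on some smooth projective model.
- The $\Gamma$-equivariant minimal model program ($\Gamma$-MMP) on this model ends with a terminal $\Gamma$-Mori fibre space. Its base and general fibre are RC.
- By the holomorphic Lefschetz formula on a resolution, every finite-order automorphism of a projective RC variety has a fixed point.

We also need the following lifting result [PS1, Corollary 3.7 and Lemma 3.9].

**(PS)** Let $V$ be a smooth projective $\Gamma$-variety, and let $V\dashrightarrow V'\to Z$ be a $\Gamma$-MMP ending in a $\Gamma$-Mori fibre space. If $V'$ or $Z$ has an invariant RC subvariety different from itself, then so does $V$.

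**Lemma 5.** Let $X$ be a terminal Fano $n$-fold with an action of a finite group $\Gamma$. Then $X$ carries the structure of an admissible $\Gamma$-space with $N=2n$.

*Proof.* For $n=1$ take an invariant round metric. Let $n\ge2$. An equivariant pluri-anticanonical embedding gives an invariant Hermitian metric on $-K_X$ with Kähler curvature form $\vartheta$. Let $\Omega$ be the associated adapted volume measure.

By [EGZ] there is a unique positive current $\omega\in[\vartheta]$ with bounded potentials such that $\omega^n$ is a constant multiple of $\Omega$. It is a smooth Kähler metric on $X_{\rm reg}$, where $\mathrm{Ric}(\omega)=\vartheta\ge0$. By uniqueness it is invariant.

Guo, Song and Sturm [GSS, Theorem 1.1 and Corollary 1.1] prove the following. On a compact klt Kähler space $X$ of dimension $n\ge2$, let $\omega$ lie in a Kähler class, have bounded potentials, and satisfy $\omega^n/\Omega\in L^p$ for some $p>1$. Suppose $\omega$ is a smooth Kähler metric on $X_{\rm reg}$ with $\mathrm{Ric}(\omega)\ge-\omega$. Then the metric completion of $X_{\rm reg}$ is a compact $\mathrm{RCD}(-1,2n)$ space, and the identity of $X_{\rm reg}$ extends to a homeomorphism of this completion with $X$.

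Applied to all positive multiples of our $\omega$, this shows that $X$ is $\mathrm{RCD}(-\epsilon,2n)$ for every $\epsilon>0$. Hence $X$ is $\mathrm{RCD}(0,2n)$. ∎

The next lemma resembles the Kraft–Schwarz argument.

**Lemma 6.** Let a finite group $\Gamma$ act faithfully on a smooth variety $V$, and let $W\subsetneq V$ be an invariant RC subvariety. Then $\Gamma$ acts with central kernel on an RC variety of dimension $\dim V-1$.

*Proof.* Let $(R,\mathfrak n)$ be the local ring at the generic point of $W$, and pass to the ring of leading terms $\operatorname{gr}R$. An element of $\Gamma$ acting trivially on $\operatorname{gr}R$ is unipotent and of finite order on each $R/\mathfrak n^i$, so it is the identity.

Thus $\Gamma$ acts faithfully on the normal bundle of the smooth locus of $W$. The projectivization of this bundle is RC of dimension $\dim V-1$. An element acting trivially on it multiplies the fibres by a constant root of unity, and so is central. ∎

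**Lemma 7.** Let $V\to C$ be a surjective $\Gamma$-morphism of smooth projective varieties with RC general fibre. Suppose $C$ is a curve with a $\Gamma$-fixed point. Then $V$ has an invariant RC subvariety $W\subsetneq V$.

*Proof.* We use induction on $\dim V$. If $\dim V=1$, then $V=C$ and we take the fixed point. Otherwise run a $\Gamma$-MMP over $C$. It ends with a Mori fibre space $V'\to Z$ over $C$, with $1\le\dim Z<\dim V$. The general fibre of $Z\to C$ is RC. Apply the induction hypothesis to an equivariant resolution of $Z$, take the image in $Z$, and use (PS). ∎

Put $\Phi(n)=120000\,n^2(\log_22n)^2$. This function is superadditive.

**Proposition 8.** Let $\Gamma=A\rtimes\langle h\rangle$ be finite, with $A$ abelian and $h$ coprime on $A$. Suppose $\Gamma$ acts birationally on an RC $n$-fold, with $A$ acting faithfully. Then $\log o(h,A)\le\Phi(n)$.

*Proof.* We use induction on $n$. Coprimality gives $A=C_A(h)\times[A,h]$, so we may assume $C_A(h)=1$. Pass to a $\Gamma$-Mori fibre space $X\to Z$. If $Z$ is a point, apply Lemma 5 and Theorem C.

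Otherwise let $k=\dim Z$, so that $0<k<n$. Let $A_1$ be the kernel of the action of $A$ on $Z$. By induction, $\log o(h,A/A_1)\le\Phi(k)$. Since $o(h,A)\le o(h,A_1)\,o(h,A/A_1)$, it suffices to show that $\log o(h,A_1)\le\Phi(n-k)$.

Choose an $h$-fixed point $z$ on an equivariant resolution of $Z$. Local coordinates at $z$ that are eigenfunctions of $h$ give an equivariant étale map $U\to\mathbb C^k$ from an invariant neighbourhood of $z$. Here $h$ acts on $\mathbb C^k$ by $\operatorname{diag}(\zeta^{d_1},\dots,\zeta^{d_k})$, where $\zeta$ is a root of unity of the same order as $h$ and all $d_i\ge1$.

For $c\in\mathbb C^k$, the map $\mathbb A^1\to\mathbb C^k$, $t\mapsto(c_it^{d_i})_i$, is equivariant for $t\mapsto\zeta t$ and passes through $c$. Let $C$ be the smooth completion of the component of $\mathbb A^1\times_{\mathbb C^k}U$ through $(0,z)$. Then $h$ acts on $C$ with a fixed point. For general $c$, the equivariant map $C\to Z$ meets any prescribed dense open set.

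Let $\Gamma_1=A_1\rtimes\langle h\rangle$ act on $C$ through $\langle h\rangle$. Let $V$ be a $\Gamma_1$-equivariant resolution of the component of $X\times_ZC$ dominating $C$. Then $\dim V=n-k+1$, the general fibre of $V\to C$ is RC, and $A_1$ acts faithfully on $V$.

Apply Lemmas 7 and 6 to the image of $\Gamma_1$ in $\operatorname{Aut}V$. We obtain an action of $\Gamma_1$ on an RC variety of dimension $n-k$. Its kernel meets $A_1$ inside $C_{A_1}(h)=1$. The induction hypothesis gives the required bound. ∎

**Proof of Theorem B.** Write $\Gamma=A\rtimes\langle h\rangle$ with $A=\mathbb Z/p$. The centre of $\Gamma$ is trivial, and every nontrivial normal subgroup contains $A$. We may take $n$ minimal.

By Lemma 6, a smooth projective model has no invariant RC subvariety other than itself. By (PS), the same holds for the total space and the base of the resulting Mori fibre space $X\to Z$.

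By minimality, $A$ acts trivially on $Z$. An $h$-fixed point of $Z$ is therefore $\Gamma$-fixed, which forces $Z$ to be a point. So $X$ is Fano and has no $\Gamma$-fixed point. Give it the metric of Lemma 5.

Let $x\in X$ be fixed by $h$. The orbit $Ax$ then has $p$ points. Let $\rho=d(x,ax)$ be the least distance between two of them. The $b$ distinct points $h^iax$ lie in $Ax$, at distance $\rho$ from $x$. The open balls of radius $\rho/2$ about these points and about $x$ are disjoint, have equal measure, and lie in $B(x,3\rho/2)$. The Bishop–Gromov inequality gives $b+1\le3^{2n}$. ∎

## 5. Proof of Theorem A

Let $\mathcal G$ be the class of finite groups acting faithfully on some RC $n$-fold. It is closed under subgroups. It is also closed under quotients, since $G/K$ acts faithfully on $X/K$. Write $\Phi=\Phi(n)$, and write $F(G)$ for the Fitting subgroup of $G$.

We use two results on $p$-groups.

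**(KZ)** An abelian $p$-group in $\mathcal G$ has rank at most $2n$ [KZ, Corollary 11].

**(H)** Suppose a $p$-group acts faithfully on a smooth projective complex $n$-fold that has a Chern number not divisible by $p^{c+1}$. Then the group embeds in $\mathrm{GL}_{np^c}(\mathbb C)$ [H, Theorem 4].

A smooth projective RC variety has Todd genus $1$, and the denominator of the $n$th Todd polynomial has $p$-adic valuation $\lfloor n/(p-1)\rfloor$. So (H) applies with $c=\lfloor n/(p-1)\rfloor$.

**Step 1. A nilpotent group in $\mathcal G$ has an abelian subgroup of index at most $e^{3n^3}$.**

Let $P\in\mathcal G$ be a $p$-group. By (H), it has a faithful representation of degree $D=np^{\lfloor n/(p-1)\rfloor}\le4^n$. If $p>n+1$, then $D<p$, so $P$ is abelian.

In general the representation is monomial. The quotient of $P$ by its diagonal subgroup therefore lies in a Sylow $p$-subgroup of $S_D$. So this quotient has a normal series with at most $\log_pD$ elementary abelian factors. By (KZ) each factor has order at most $p^{2n}$. The diagonal subgroup thus has index at most $D^{2n}\le2^{4n^2}$.

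There are at most $n$ primes $p\le n+1$, and the claim follows.

**Step 2. If $R\in\mathcal G$ is solvable, then $\log|R:F(R)|\le12n\Phi$.**

Let $M=F(R)/\operatorname{Frat}(R)$ and $L=F(R/F(R))$. By Gaschütz's theorem, $M$ is a faithful completely reducible $R/F(R)$-module, possibly of mixed characteristic. By the Pálfy–Wolf theorem, a solvable group $S$ satisfies $|S|\le|F(S)|^{13/4}$. For both results see [MW, Theorems 1.12 and 3.5]. In particular $|R:F(R)|\le|L|^4$.

The Sylow $p$-subgroup of $L$ is normal in $R/F(R)$, so it acts trivially on the $p$-part of $M$. Hence every element of $L$ is coprime on $M$. Lifting such an element to $R/\operatorname{Frat}(R)\in\mathcal G$ and applying Proposition 8 shows that its order is at most $e^\Phi$.

By (KZ), every abelian subgroup of $L$ then has order at most $e^{2n\Phi}$. Step 1 gives $\log|L|\le3n^3+2n\Phi\le3n\Phi$, which proves the claim.

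**Step 3. If $G\in\mathcal G$ has solvable radical $R$, then $\log|G:R|\le149n\Phi$.**

Let $T_1\times\dots\times T_k\in\mathcal G$ be the socle of $G/R$, with each $T_i$ nonabelian simple. Each $T_i$ has even order, so $k\le2n$ by (KZ). Each $T_i$ is $2$-generated, so $|\operatorname{Aut}T_i|\le|T_i|^2$. Hence
$$|G:R|\le k!\prod_i|T_i|^2.$$

First consider the factors isomorphic to some $\mathrm{PSL}_2(\mathbb F_q)$, $q\ge4$. A Borel subgroup $B_i$ of such a factor has
$$|B_i:F(B_i)|=\frac{q-1}{\gcd(2,q-1)},\qquad |T_i|\le|B_i:F(B_i)|^6.$$
Apply Step 2 to $\prod B_i$. It shows that these factors contribute at most $72n\Phi$ to $\sum_i\log|T_i|$.

Every other factor $T$ satisfies $\log|T|\le\Phi$, by the classification:

- If $T$ is sporadic or the Tits group, then $|T|<10^{54}$.
- If $T$ is alternating of degree $m$, then it contains $(\mathbb Z/2)^{2\lfloor m/4\rfloor}$. So $m\le4n+3$ by (KZ).
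- Suppose $T$ is of Lie type in characteristic $p$, and not of type $A_1$. Its Sylow $p$-subgroup is nonabelian, so $p\le n+1$ by Step 1. Let $l$ be the rank of the ambient algebraic group. Let $q\ge\sqrt p$ be the absolute value of the eigenvalues of the Steinberg endomorphism on the character lattice. That algebraic group has dimension at most $4l^2$, so $|T|\le q^{4l^2}$. The simple root subgroups give an elementary abelian quotient of the Sylow $p$-subgroup of order $q^l$. By (KZ), $q^l\le p^{2n}$. Hence $l\le4n$ and $|T|\le(n+1)^{32n^2}$.

Thus $\sum_i\log|T_i|\le74n\Phi$. Since $\log k!\le n\Phi$, the claim follows.

**Conclusion.** Let $G\in\mathcal G$ have solvable radical $R$. Since $F(G)=F(R)$, Steps 2 and 3 give $\log|G:F(G)|\le161n\Phi$.

By the Chermak–Delgado theorem [I, Theorem 1.41], a finite group with an abelian subgroup of index $i$ has a characteristic abelian subgroup of index at most $i^2$. By Step 1, $F(G)$ therefore has a characteristic abelian subgroup $A$ of index at most $e^{6n^3}$. This subgroup is normal in $G$, and
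$$\log|G:A|\le161n\Phi+6n^3\le2\cdot10^7\,n^3(\log_22n)^2 .\qquad∎$$

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Bakry–Émery curvature-dimension condition and Riemannian Ricci curvature bounds*, Ann. Probab. 43 (2015).

[AT] L. Ambrosio, D. Trevisan, *Well-posedness of Lagrangian flows and continuity equations in metric measure spaces*, Anal. PDE 7 (2014).

[B] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

[CK] B. Chow, R. Koirala, *The Fisher metric of the Ricci flow heat kernel*, arXiv:2608.14478.

[CN] T. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).

[EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *Singular Kähler–Einstein metrics*, J. Amer. Math. Soc. 22 (2009).

[G] N. Gigli, *On the differential structure of metric measure spaces and applications*, Mem. Amer. Math. Soc. 236 (2015).

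[Ge] J. Ge, *Heat kernel geometry and Gromov's volume growth conjecture*, arXiv:2608.13553.

[GKMS] F. Galaz-García, M. Kell, A. Mondino, G. Sosa, *On quotients of spaces with Ricci curvature bounded below*, J. Funct. Anal. 275 (2018).

[GM] N. Gigli, S. Mosconi, *The abstract Lewy–Stampacchia inequality and applications*, arXiv:1401.4911.

[GRS] N. Gigli, T. Rajala, K.-T. Sturm, *Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below*, J. Geom. Anal. 26 (2016).

[GSS] B. Guo, J. Song, J. Sturm, *Ricci entropy, RCD structures and Kähler spaces*, arXiv:2609.28986.

[H] O. Haution, *Essential $p$-dimension and Chern numbers*, arXiv:2608.08877.

[I] I. M. Isaacs, *Finite Group Theory*, Amer. Math. Soc., 2008.

[JLZ] R. Jiang, H. Li, H. Zhang, *Heat kernel bounds on metric measure spaces and some applications*, Potential Anal. 44 (2016).

[KS] H. Kraft, G. W. Schwarz, *Compression of finite group actions and covariant dimension*, J. Algebra 313 (2007).

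[KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.

[KZ] J. Kollár, Z. Zhuang, *Essential dimension of isogenies*, arXiv:2402.15362.

[M] J. Moraga, *Cluster type varieties*, arXiv:2602.23584.

[MW] O. Manz, T. Wolf, *Representations of Solvable Groups*, Cambridge Univ. Press, 1993.

[PS1] Yu. Prokhorov, C. Shramov, *Jordan property for Cremona groups*, Amer. J. Math. 138 (2016); arXiv:1211.3563.

[PS2] Yu. Prokhorov, C. Shramov, *Jordan constant for Cremona group of rank 3*, Mosc. Math. J. 17 (2017).

[R] Z. Reichstein, *The Jordan property of Cremona groups and essential dimension*, Arch. Math. 111 (2018).

[Se] J.-P. Serre, *A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field*, Mosc. Math. J. 9 (2009).

[X] J. Xu, *A remark on the rank of finite $p$-groups of birational automorphisms*, C. R. Math. 358 (2020).

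[Y] E. Yasinsky, *The Jordan constant for Cremona group of rank 2*, arXiv:1610.09654.
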